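\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\hR}{{\widehat R}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

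\begin{document}
\title[Malgrange division within a Denjoy--Carleman class]
{Malgrange division within a quasianalytic Denjoy--Carleman class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A linear system with quasianalytic coefficients that is formally solvable at every point has a $\cC^\infty$ solution, by a theorem of Bierstone and Milman. We determine the quasianalytic Denjoy--Carleman classes in which there is always a solution in the class of the data. They are characterized by a growth condition on the weight sequence, and they are exactly the classes whose local rings are Noetherian in every dimension. The classical logarithmic classes are among them.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
A Denjoy--Carleman class $\cQ_M$ consists of the $\cC^\infty$ functions whose derivatives are controlled by a logarithmically convex sequence $M=(M_k)$. It is quasianalytic if its germs are determined by their Taylor series (see \S\ref{subsec:DC} for our assumptions). Such a class admits resolution of singularities \cite{BM04}, but Weierstrass division fails unless the class is that of analytic functions \cite{Ch}.

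Bierstone and Milman \cite[Thm.\,1.1]{BM17} proved that a vector equation
\begin{equation}\label{eq:main}
f=\sum_{j=1}^q g_j\Phi_j,
\end{equation}
with $f$ of class $\cC^\infty$ and quasianalytic $\Phi_j$, has a $\cC^\infty$ solution provided that it has a formal solution at every point. They left open whether the $g_j$ can be chosen in the given class when $f$ belongs to it. The local form of this question is whether the rings of germs are Noetherian, a problem that goes back to Childress \cite{Ch}; see also \cite[\S6]{BM04}, \cite[\S3.6]{Th}. We settle both questions for every quasianalytic Denjoy--Carleman class. Put $\om(t):=\sup_k\log(t^k/M_k)$, and consider the following condition:
\begin{equation}\label{eq:G}\tag{G}
\begin{gathered}
\text{for every $\beta<1$, there exists $C>1$ such that}\\
\om(Ct)\geq \om(t)\exp(t^\beta)\quad\text{for all large }t.
\end{gathered}
\end{equation}

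\begin{theorem}\label{thm:main}
Let $\cQ=\cQ_M$ be a quasianalytic Denjoy--Carleman class, other than the analytic class. The following are equivalent.
\begin{enumerate}
\item $M$ satisfies \eqref{eq:G}.
\item For all $n,p,q$, all open $U\subset\IR^n$ and all $f,\Phi_1,\ldots,\Phi_q\in\cQ(U)^p$, equation \eqref{eq:main} has a solution $g_1,\ldots,g_q\in\cQ(U)$ whenever it has a formal solution at every point of $U$.
\item For all $n,p,q$ and all germs $f,\Phi_1,\ldots,\Phi_q$ of $\cQ$-mappings $(\IR^n,0)\to\IR^p$, equation \eqref{eq:main} has a solution in germs of class $\cQ$ whenever it has a formal solution at $0$.
\item The ring $R_n$ of germs of class $\cQ$ at $0\in\IR^n$ is Noetherian for every $n$.
\item $R_n$ is Noetherian for some $n\geq2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Assume \eqref{eq:G}. Then $R_n$ is an excellent Henselian regular local ring, and has the Artin approximation property for polynomial equations. The sheaf $\cQ$ is coherent, and $H^1(U,\cF)=0$ for every coherent sheaf $\cF$ of $\cQ$-modules on an open set $U\subset\IR^n$.
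\end{corollary}

Condition \eqref{eq:G} holds for $M_k=(\log(k+e))^{ak}$, $0<a\leq 1$, and for Denjoy's classes defined by iterated logarithms, but not for all quasianalytic classes (Remark \ref{rem:examples}).

The closest earlier work is that of Belotto da Silva and Kiro \cite{BK}. They introduced a scale of conditions $(G_\beta)$, whose conjunction over $\beta<1$ is \eqref{eq:G}, and proved that \eqref{eq:G} implies that $R_2$ is Noetherian. They also constructed particular weights for which $R_2$ is not Noetherian, and found a sharp value of $\beta$ for division by a given analytic germ in the plane. What is new in Theorem \ref{thm:main} is the sufficiency of \eqref{eq:G} in all dimensions, locally and globally, and its necessity for every weight. For a single equation with one unknown, solutions in a possibly larger quasianalytic class were obtained in \cite{Now}, \cite{BBB}. We do not decide whether systems have solutions in a larger quasianalytic class when \eqref{eq:G} fails.

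As in \cite{BK}, we approximate by holomorphic functions on thin strips, show that the approximants of $f$ are very small on the complex zero set close to the real points, and propagate this estimate. The argument of \cite{BK} follows the Puiseux branches of an analytic plane curve, and reaches other divisors by finite determinacy. Here the singularities are not isolated and the complex zero set is defined only approximately. We construct holomorphic strips in it from paths that are definable in an $o$-minimal structure. This gives division by a reduced complete intersection, up to a power of a Jacobian (Section \ref{sec:ci}), which turns out to be enough for Noetherianity (Section \ref{sec:noeth}). Local solutions are patched in Section \ref{sec:patch}. The necessity of \eqref{eq:G} is proved in \S\ref{subsec:nec}; it can be read directly after \S\ref{subsec:DC}, and shows where the condition comes from.

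\section{Quasianalytic classes}\label{sec:quasian}
We write $|z|$ for the maximum norm on $\IC^n$, and $T^l_af(z):=\sum_{|\al|\leq l}\p^\al f(a)z^\al/\al!$. The letter $C$ denotes constants which may change from line to line.

\subsection{Denjoy--Carleman classes}\label{subsec:DC}
We normalize $M$ so that $M_0=1\leq M_1$, and assume that the quotients $\mu_k:=M_k/M_{k-1}$ are nondecreasing and unbounded, that $\sup\mu_k^{1/k}<\infty$, and that $\sum 1/(k\mu_k)=\infty$. A $\cC^\infty$ function $f$ is of class $\cQ=\cQ_M$ if, on every compact subset of its domain,
\begin{equation}\label{eq:DC}
|\p^\al f|\leq AB^{|\al|}\al!\,M_{|\al|}\quad\text{for all }\al,
\end{equation}
with suitable $A,B$. The class is quasianalytic, and is closed under composition, differentiation, inverse mappings and division by a coordinate \cite{BM04}. We regard $R=R_n$ as a subring of $\hR:=\IR[\![x_1,\ldots,x_n]\!]$. Its maximal ideal $\fm$ is generated by the coordinates, and $R/\fm^l=\hR/\fm^l\hR$.

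Let $N(t)$ be the number of $k\geq1$ with $\mu_k\leq t$. For $t\geq e$, we have $\om(t)=\int_1^tN(s)\,ds/s$, and
\begin{equation}\label{eq:om}
e^{-\om(t)}=M_{N(t)}t^{-N(t)},\qquad N(t/e)\leq\om(t)\leq N(t)\log t.
\end{equation}

\begin{remark}\label{rem:examples}
Suppose that $\mu_{k^2}=O(\mu_k)$ and $\mu_k\leq(\log k)^{1+o(1)}$. Then $N(Ct)\geq N(t)^2$ and $\log N(t)\geq t^{1-o(1)}$, so \eqref{eq:G} follows from \eqref{eq:om}. This covers the examples in the Introduction. On the other hand, let $\mu_k=j!$ for $k_j\leq k<k_{j+1}$, where $k_1=1$ and $k_{j+1}\geq k_j\exp(j!)$. The class is quasianalytic, and \eqref{eq:G} fails at $t=j!$.
\end{remark}

\subsection{Definable sets}\label{subsec:def}
The restrictions of $\cQ$-functions to compact boxes generate a polynomially bounded $o$-minimal structure \cite{RSW}. ``Definable'' refers to this structure. We use three facts.
\begin{enumerate}
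\item[(D1)] A positive definable function of $t$ exceeds $t^{-\ell}$ for some $\ell$ and all large $t$. A continuous definable mapping on a compact set is H\"older continuous \cite{DM}.
\item[(D2)] If $\rho$ is a continuous definable function on a compact set $W$, there is a definable homeomorphism $h$ from a finite simplicial complex onto $W$ such that $\rho\circ h$ is affine on each simplex \cite[Thm.\,4.5]{Cos}.
\item[(D3)] Given $r$ and a definable family of compact connected subsets of a fixed cube, of dimension $\leq1$, there is a constant $C$ such that any two points of a member $\Gamma$ are joined by a path $\IR\to\Gamma$ of $\cC^r$ norm $\leq C$ which is constant on $(-\infty,0]$ and on $[1,\infty)$.
\end{enumerate}
For (D3), recall that each $\Gamma$ is the union of the images of a bounded number of mappings $(0,1)\to\Gamma$ of bounded $\cC^{r+1}$ norm, by the Yomdin--Gromov theorem in the form of \cite[Cor.\,5.2]{PW}. These extend to $[0,1]$. Since $\Gamma$ is connected, two points are joined by a chain of boundedly many subarcs. Reparametrize each subarc by a fixed smooth function which is stationary near the endpoints, and concatenate.

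\subsection{Continuation of formal solutions}
The following holds in any quasianalytic class in the sense of \cite{BM17}. Arcs are used in a similar way in \cite{Now}, \cite{Bib}, \cite{BBB}.

\begin{proposition}\label{prop:contin}
If $f$ and the $\Phi_j$ are of class $\cQ$, and \eqref{eq:main} has a formal solution at $0$, then it has a formal solution at every point near $0$.
\end{proposition}

\begin{proof}
Let $A_l(a)$ be the matrix of the linear map $(u_j)\mapsto\sum u_j\Phi_j$ on $l$-jets at $a$, and $A'_l(a)$ the corresponding matrix for $\Phi_1,\ldots,\Phi_q,f$. By Krull's intersection theorem, there is a formal solution at $a$ if and only if $A_l(a)$ and $A_l'(a)$ have the same rank for all $l$. These ranks are determined by the diagrams of initial exponents of the two modules generated by the Taylor series at $a$. By \cite[Thm.\,5.1]{BM17}, a neighbourhood of $0$ is a finite union of differences $X\setminus Z$ of closed $\cQ$-sets, on each of which both diagrams are constant.

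It is enough to consider a set $X\setminus Z$ adherent to $0$. By curve selection \cite[Thm.\,6.2]{BM04}, there is a $\cQ$-arc $\ga$ with $\ga(0)=0$ and $\ga(s)\in X\setminus Z$ for small $s>0$. Quasianalyticity, applied to the minors, shows that the rank of $A_l$ on $X\setminus Z$ is the rank over $\IR(\!(s)\!)$ of the Taylor series of $A_l\circ\ga$; likewise for $A'_l$. Substituting $\hat\ga(s)+x$ for $x$ in the formal solution at $0$, we see that the latter two ranks are equal.
\end{proof}

\section{Holomorphic approximation}\label{sec:approx}
\emph{In Sections \ref{sec:approx}--\ref{sec:patch}, we assume \eqref{eq:G}.} The parameter $t$ runs through the large powers of $2$, and constants are independent of $t$. We say that $\varepsilon(t)\geq0$ is \emph{negligible} if $\varepsilon(t)\leq e^{-\om(ct)}$ for some $c>0$ and all large $t$. By \eqref{eq:G} and \eqref{eq:om}, $\om(t)$ and $N(t)$ eventually exceed $\exp(t^{1/2})$. Moreover, if $\varepsilon(t)$ is negligible, then so are
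\begin{equation}\label{eq:negl}
t^A\varepsilon(t)\quad(A>0)\qquad\text{and}\qquad \varepsilon(t)^{\exp(-t^\beta)}\quad(\beta<1).
\end{equation}
In particular, sums and fixed positive powers of negligible functions are negligible.

Let $K\subset\IR^n$ be a compact box, possibly degenerate. We write $\cQ(K)$ for the ring of germs along $K$, and set
\[
S_t(K,c):=\{x+iy:\ \dist(x,K)<c,\ |y|<c/t\}.
\]
The next two lemmas are a version of Dyn'kin's description of the class \cite{Dyn}; cf.\ \cite{BK}.

\begin{lemma}\label{lem:approx}
Let $f\in\cQ(K)$. For small $c>0$, there are holomorphic functions $f_t$ on $S_t(K,2c)$ with the following properties, where $a$ is real, $\dist(a,K)\leq c$ and $|z|\leq c/t$.
\begin{enumerate}
\item $|f_t(a+z)-T_a^{N(t)}f(z)|\leq e^{-\om(t)}$.
\item For each $\al$, the derivatives $\p^\al f_t(a+z)$ and $\p^\al T_a^{N(t)}f(z)$ are uniformly bounded, and $\sup_a|\p^\al f_t(a)-\p^\al f(a)|$ is negligible.
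\item The supremum of $|f_{2t}-f_t|$ on $S_{2t}(K,c)$ is negligible.
\end{enumerate}
All constants depend only on a neighbourhood of $K$ where \eqref{eq:DC} holds, and on $A,B$.
\end{lemma}

\begin{proof}
Write $N=N(t)$ and $F(x,\zeta):=T^N_xf(\zeta-x)$. Then
\[
\frac{\p F}{\p x_j}=\sum_{|\al|=N}\p_j\p^\al f(x)\frac{(\zeta-x)^\al}{\al!}.
\]
If $|\zeta-x|\leq4c/t$ and $c$ is small, this is $O(2^{-N}e^{-\om(t)})$, by \eqref{eq:om} and since $M_{N+1}\leq C^{N+1}M_N$. So the same bound holds for $\bar\p\tilde f$ on the convex set $S_t(K,4c)$, where $\tilde f(\zeta):=F(\re\zeta,\zeta)$. H\"ormander's $L^2$ theorem \cite[Ch.\,4]{Hor} and the interior estimate for $\bar\p$ give $u$ with $\bar\p u=\bar\p\tilde f$ and $|u|\leq Ct^n2^{-N}e^{-\om(t)}$ on $S_t(K,3c)$. Put $f_t:=\tilde f-u$. Integrating $\p F/\p x$ from $a$ to $\re(a+z)$, we get (1), even for $|z|\leq2c/t$.

Since $M_l\leq M_{|\al|}t^{l-|\al|}$ for $|\al|\leq l\leq N$, we have $|\p^\al T^N_af(z)|\leq C_\al\sum_l l^{|\al|}(Cc)^l<\infty$. The rest of (2) follows from Cauchy's estimates. Finally, (3) follows from (1), because $M_l(2t)^{-l}\leq e^{-\om(t)}$ for $N(t)\leq l\leq N(2t)$.
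\end{proof}

\begin{lemma}\label{lem:sum}
If $v_t$ is holomorphic on $S_t(K,c)$ and $|v_t|\leq Ce^{-\om(ct)}$, then $\sum_t v_t$ satisfies \eqref{eq:DC} at the real points within distance $c/2$ of $K$, with constants depending only on $C,c$.
\end{lemma}

\begin{proof}
At these points, $|\p^\al v_t|\leq C\al!\,(2t/c)^{|\al|}M_{|\al|+1}(ct)^{-|\al|-1}$, and $\sum 1/t<\infty$.
\end{proof}

Write $S_t(c):=S_t(\{0\},c)$. Consider families $F=(F_t)$ such that, for some $c$ and $A$ and all large $t$, $F_t$ is holomorphic on $S_t(c)$ and $|F_t|\leq t^A$. We say that $F$ is \emph{negligible on} sets $Z_t$ if the supremum of $|F_t|$ on $Z_t\cap S_t(c)$ is negligible, for some $c>0$. Let $\cA$ be the ring of such families, modulo those that are negligible on $\IC^n$. The shift $(\sigma F)_t:=F_{2t}$ is an endomorphism of $\cA$ which commutes with differentiation. It has three properties that we will need:
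\begin{itemize}
\item The families given by Lemma \ref{lem:approx} are fixed by $\sigma$.
\item If $\sigma F=F$, then $F_t$ converges at the real points near $0$ to a complex-valued function of class $\cQ$, by Lemma \ref{lem:sum}.
\item $\sigma-1$ is surjective, since $F=\sigma H-H$ with $H_t:=\sum_{t_0\leq s<t}F_s$.
\end{itemize}

\section{Division by a complete intersection}\label{sec:ci}

\begin{theorem}\label{thm:ci}
Let $1\leq k<n$, $\Phi=(\Phi_1,\ldots,\Phi_k)\in R^k$ and $\De:=\det(\p\Phi_i/\p x_j)_{i,j\leq k}$. Suppose that $(\Phi,\De)\hR$ is a proper ideal of height $k+1$, and put $m:=2n+3$. If $f\in R\cap(\Phi)\hR$, then $\De^{m(k+1)}f\in(\Phi)R$.
\end{theorem}

The proof occupies this section. Complete $(\Phi,\De)$ by linear forms to a system of parameters $G=(G_1,\ldots,G_n)$ of $\hR$, and put $\nu:=\dim_\IR\hR/(G)$. Take $f_t$ and $\Phi_t$ from Lemma \ref{lem:approx}, let $\De_t$ be the Jacobian minor of $\Phi_t$ corresponding to $\De$, and complete $(\Phi_t,\De_t)$ to $G_t$ by the same linear forms. The derivatives of $G_t$ of any given order are bounded, and differ negligibly from those of $G$ at real points. For $0\leq j\leq k$, set
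\[
V_{j,t}:=\{\Phi_{1,t}=\cdots=\Phi_{j,t}=0\}.
\]
We take $c\in(0,1)$ small enough for Lemma \ref{lem:approx} to apply to $f$ and $G$, and such that $\hat f_a\in(\hat\Phi_a)$ for all real $a$ with $|a|\leq c$ (Proposition \ref{prop:contin}).

\subsection{Finite mappings}

\begin{lemma}\label{lem:finite}
There is a neighbourhood $\cP$ of $T_0^\nu G$, in the space of polynomial mappings $\IC^n\to\IC^n$ of degree $\leq\nu$, with the following properties.
\begin{enumerate}
\item If $P\in\cP$, then $|P(z)|\geq c_P|z|^\nu$ near $0$, for some $c_P>0$.
\item Given $C_0$, there are $\kappa,\rho_0>0$ as follows. Let $0<\rho\leq\rho_0$, and let $H$ be holomorphic near $\{|z-z_0|\leq2\rho\}$, with derivatives of order $\nu+1$ bounded by $C_0$ and with $T^\nu_{z_0}H-H(z_0)\in\cP$. Then there is a polydisc $D$ centred at $z_0$, with radii in $[\rho,2\rho]$, such that $|H-H(z_0)|\geq\kappa\rho^\nu$ on $\p D$. Moreover, $H(D)$ contains $\{|w-H(z_0)|<\kappa\rho^\nu\}$.
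\end{enumerate}
\end{lemma}

\begin{proof}
Since $\fm^\nu\hR\subset(G)$, the components of $T^\nu_0G$ also generate $(G)$. Let $P_\la$ be obtained by adding independent variables $\la$ to the coefficients of $T^\nu_0G$. By the analytic preparation theorem, $\IC\{z,\la\}/(P_\la(z))$ is generated by $\nu$ elements over $\IC\{\la\}$. By the Cayley--Hamilton theorem, the ideal $(P_\la(z))$ contains a monic polynomial $W_{i,\la}(z_i)$ of degree $\nu$, for each $i$. Thus $|W_{i,\la}(z_i)|\leq C|P_\la(z)|$ for small $(z,\la)$, and (1) follows.

For (2), choose the $i$th radius at distance $\geq\rho/(2\nu)$ from the moduli of the roots of $W_{i,\la}$, where $P_\la=T^\nu_{z_0}H-H(z_0)$. The error in Taylor's formula is $O(\rho^{\nu+1})$, so we get the lower bound on $\p D$. Over $\{|w-H(z_0)|<\kappa\rho^\nu\}$, the mapping $H|_D$ is proper, hence finite and surjective.
\end{proof}

We decrease $c$ so that the condition on the $\nu$-jet holds, for large $t$, for $G_t$ at the points of $S_t(c)$, and for $T^{N(t)}_aG$ at $z_0$ whenever $|a|\leq c$ and $|z_0|\leq c/t$.

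\begin{lemma}\label{lem:max}
Let $0\leq j\leq k$. If $F\in\cA$ is negligible on $V_{j,t}\cap\{|G_{j+1,t}|\geq t^{-\nu-1}\}$, then it is negligible on $V_{j,t}$.
\end{lemma}

\begin{proof}
Suppose that the hypothesis holds in $S_t(c')$, $c'\leq c$. Let $z_0\in V_{j,t}\cap S_t(c'/2)$ with $|G_{j+1,t}(z_0)|<t^{-\nu-1}$. Apply Lemma \ref{lem:finite}(2) to $G_t$, with $\rho=c'/(8t)$. The analytic set
\[
Y:=\{z\in D:\ G_{i,t}(z)=G_{i,t}(z_0)\text{ for all }i\neq j+1\}\subset V_{j,t}
\]
has no isolated points. On $\overline Y\cap\p D$, we have $|G_{j+1,t}|\geq\kappa\rho^\nu-t^{-\nu-1}\geq t^{-\nu-1}$. Apply the maximum principle to $F_t$ on $Y$.
\end{proof}

\subsection{Estimates on the complex zero set}
Let $K:=[-c/2,c/2]^n$.

\begin{lemma}\label{lem:initial}
There is an integer $\ell\geq2$ such that the supremum of $|f_t|$ on $\{z\in V_{k,t}:\ \re z\in K,\ |\im z|\leq t^{-\ell}\}$ is negligible.
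\end{lemma}

\begin{proof}
For $a\in K$, put $r(a):=\min\{1,|\Phi(a)|\}$ if $\Phi(a)\neq0$. If $\Phi(a)=0$, let $r(a)$ be the largest $r\leq1$ such that
\[
|T_a^\nu G(\zeta)-G(a)|\geq r|\zeta|^\nu\quad\text{for all }\zeta\in\IC^n,\ |\zeta|\leq r.
\]
The function $r$ is definable, and positive by Lemma \ref{lem:finite}(1). For real $t\geq1$, consider the numbers $\rho\in(0,1]$ such that every $z$ with $\re z\in K$ and $|\im z|\leq\rho$ satisfies
\begin{equation}\label{eq:cover}
|z-a|<(r(a)/t)^{\nu+2}\quad\text{for some $a\in K$ with }r(a)\geq\rho.
\end{equation}
By compactness of $K$, all small $\rho$ have this property. Their supremum is a definable function of $t$. By (D1), we can take $\rho=t^{-\ell}$, for some $\ell\geq2$ and all large $t$.

Let $z$ be as in the statement, and take $a$ and $r=r(a)\geq t^{-\ell}$ as in \eqref{eq:cover}. Then $|\Phi(a)|\leq C|z-a|+e^{-\om(t)}<r$, so that $\Phi(a)=0$. Put
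\[
N:=N(t),\qquad H:=T_a^NG-G(a),\qquad F:=T^N_af.
\]
The first $k$ components $H'$ of $H$ satisfy $|H'(z-a)|\leq e^{-\om(t)}$. Lemma \ref{lem:finite}(2) gives a point $\zeta_1$ with $H'(\zeta_1)=0$ and $|\zeta_1-(z-a)|\leq Ce^{-\om(t)/\nu}$. Hence $f_t(z)-F(\zeta_1)$ is negligible, and $|\zeta_1|\leq2(r/t)^{\nu+2}$. It remains to estimate $F(\zeta_1)$. We can assume that $\zeta_1\neq0$, since $F(0)=0$.

Let $s:=cr/t$. By Taylor's formula, $|H(\zeta)|\geq r|\zeta|^\nu/2$ for $|\zeta|\leq s$. In particular, $v:=H(\zeta_1)\neq0$. The analytic set
\[
Y:=\{\zeta:\ 0<|\zeta|<s,\ H(\zeta)\in\IC v\}
\]
contains $\zeta_1$ and has no isolated points. On $Y$ we have $H'=0$, and $H=\la v$ with $\la$ holomorphic and $|\la|\geq r|\zeta|^\nu/(2|v|)$. Since $\hat f_a\in(\hat\Phi_a)$, we have $F(\zeta)=O(|\zeta|^{N+1})$ as $\zeta\to0$ in $Y$ (no uniformity is needed here). So $F^\nu/\la^N$ tends to $0$ at the origin. Where $|\zeta|=s$, the function $F$ is uniformly bounded and $|\la|\geq t$, because $|v|\leq C(r/t)^{\nu+2}$. The maximum principle gives $|F(\zeta_1)|^\nu\leq Ct^{-N}\leq Ce^{-\om(t)}$.
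\end{proof}

The next step is the one that uses the full strength of \eqref{eq:G}.

\begin{proposition}\label{prop:propag}
$(f_t)$ is negligible on $V_{k,t}$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:max} and \ref{lem:initial}, it is enough to estimate $f_t(z_0)$ uniformly for
\[
z_0\in V_{k,t}\cap S_t(c/4),\qquad|\De_t(z_0)|\geq t^{-\nu-1},\qquad|\im z_0|>t^{-\ell}.
\]
All constants below are independent of $z_0$. Put $B:=\ell(\nu+2)+1$ and $L:=4B+2$.

\smallskip\noindent
\emph{Step 1. A short definable path.} Write $u^{[L]}(x+iy):=T^L_xu(iy)$. On $S_t(c)$, the differences $\Phi_t-\Phi^{[L]}$ and $\De_t-\De^{[L]}$ are bounded by $C|y|^{L+1}$ plus a negligible term. For large $t$, the point $z_0$ therefore lies in the compact definable set
\[
W:=\{x+iy:\ |x|\leq c/4,\ |y|\leq1,\ |\Phi^{[L]}|\leq|y|^L,\ |\De^{[L]}|\geq|y|^{\nu+2}\},
\]
which does not depend on $t$. Apply (D2) to the function $|y|$ on $W$. Since $|\im z_0|<1/t$, the point $h^{-1}(z_0)$ lies in a simplex within distance $C/t$ of the face on which $|y|\circ h=0$. Along a segment of length $\leq C/t$ from $h^{-1}(z_0)$ to this face, $|y|\circ h$ decreases linearly. Stop where it equals $t^{-\ell}/2$, and take the image by $h$. We get an arc $\Gamma\subset W$ from $z_0$ to a point $z_1$ with $|\im z_1|=t^{-\ell}/2$. These arcs belong to a fixed definable family. Since $h$ is H\"older continuous, $\operatorname{diam}\Gamma\leq t^{-2\ep}$ for a fixed rational $\ep\in(0,1/2]$. On $\Gamma$,
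\begin{equation}\label{eq:arc}
|\Phi_t|\leq Ct^{-L},\qquad|\De_t-\De^{[L]}|\leq Ct^{-L},\qquad|\De^{[L]}|\geq t^{-B}.
\end{equation}

Apply (D3) to the image of $\Gamma$ by $z\mapsto(t^{2\ep}(z-z_0),\,t^{-B}/\De^{[L]}(z))$. We get a path $\ga:\IR\to\Gamma$, equal to $z_1$ on $(-\infty,0]$ and to $z_0$ on $[1,\infty)$, such that $t^{2\ep}(\ga-z_0)$ and $b:=t^{-B}/(\De^{[L]}\circ\ga)$ have bounded $\cC^{2L}$ norms.

\smallskip\noindent
\emph{Step 2. A holomorphic strip.} Let $\eta:=t^{\ep-1}\leq t^{-1/2}$. Fix a function $\psi$ whose Fourier transform is smooth, compactly supported and equal to $1$ near $0$. It is entire and rapidly decreasing on horizontal strips, with integral $1$ and vanishing higher moments. The convolutions $\ga^*,b^*$ of $\ga,b$ with $\eta^{-1}\psi(\cdot/\eta)$ are entire, and differ from $\ga,b$ on $\IR$ by $O(\eta^{2L})=O(t^{-L})$. For $|\im\tau|\leq2\eta$, we have $b^*=O(1)$ and $(\ga^*)'=O(t^{-2\ep})$, and hence
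\[
|\ga^*(\tau)-\ga(\re\tau)|=O(t^{-1-\ep}).
\]
Adding a constant of size $O(t^{-L})$, we arrange that $\ga^*(1)=z_0$. Then $\ga^*$ maps $\{|\im\tau|\leq2\eta\}$ into $S_t(c/2)$.

The functions $\Phi_t\circ\ga^*$ and $b^*\cdot(\De_t\circ\ga^*)-t^{-B}$ are uniformly bounded on this strip, and are $O(t^{-L})$ on $\IR$, by \eqref{eq:arc}. By the three lines theorem, they are $O(t^{-2B-1})$ for $|\im\tau|\leq\eta$. In particular, $|\De_t\circ\ga^*|\geq t^{-B}/C$ there. So the matrix $J(\tau):=(\p\Phi_{i,t}/\p z_j)_{i,j\leq k}(\ga^*(\tau))$ has an inverse of norm $O(t^B)$, and
\[
v\mapsto v-J(\tau)^{-1}\Phi_t(\ga^*(\tau)+(v,0))
\]
is a contraction of $\{v\in\IC^k:|v|\leq t^{-B-1/2}\}$. Its fixed point $v(\tau)$ is holomorphic in $\tau$, with $v(\tau)=O(t^{-B-1})$ and $v(1)=0$. Thus $\tilde\ga:=\ga^*+(v,0)$ maps $\{|\im\tau|<\eta\}$ holomorphically into $V_{k,t}\cap S_t(c)$, and $\tilde\ga(1)=z_0$.

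\smallskip\noindent
\emph{Step 3. Propagation.} For real $\tau\leq0$, we have $\tilde\ga(\tau)=z_1+O(t^{-B-1})$. By Lemma \ref{lem:initial}, $|f_t\circ\tilde\ga|\leq\varepsilon(t)$ on $(-\infty,0]$, with $\varepsilon(t)$ negligible. The mapping $\tau\mapsto(e^{\pi\tau/\eta}-1)^{1/2}$ takes the strip slit along $(-\infty,0]$ onto the right half-plane. It shows that the harmonic measure of the slit at $\tau=1$ is $(2/\pi)\arcsin e^{-\pi/(2\eta)}$. Since $f_t$ is uniformly bounded, the two constants theorem gives
\[
|f_t(z_0)|\leq C\varepsilon(t)^{\theta},\qquad\theta=\frac2\pi\exp\left(-\frac\pi2t^{1-\ep}\right).
\]
This is negligible, by \eqref{eq:negl}.
\end{proof}

\subsection{A division formula}
We now also write $f,\Phi_i,\De$ for the elements $(f_t)$, $(\Phi_{i,t})$, $(\De_t)$ of $\cA$. They are fixed by $\sigma$.

\begin{lemma}\label{lem:div}
Let $1\leq j\leq k$. If $F\in\cA$ is negligible on $V_{j,t}$, then $\De^mF\in(\Phi_1,\ldots,\Phi_j)\cA$.
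\end{lemma}

\begin{proof}
Decrease $c$ so that the hypothesis holds in $S_t(c)$. Put $\Psi:=(\Phi_{1,t},\ldots,\Phi_{j,t})$, and let $\|\cdot\|$ be the Euclidean norm. We first show that
\begin{equation}\label{eq:vol}
\int_{S_t(3c/4)\cap\{\|\Psi\|\leq s\}}|\De_t|^m\leq Ct^{2n}s^{2j},\qquad s>0.
\end{equation}
The part of $S_t(3c/4)$ where $\la/2<|\De_t|\leq\la$ is covered by $O((t/\la)^{2n})$ polydiscs of radius $c_1\la/t$, centred in that part. If $c_1$ is a small constant, the bounded mapping $(\Phi_t,z_{k+1},\ldots,z_n)$ is injective on each of them, with $|\De_t|\geq\la/4$, because its first and second derivatives are bounded. By a change of variables, $\{\|\Psi\|\leq s\}$ meets each polydisc in a set of volume $O(s^{2j}/\la^2)$. Summation over dyadic $\la\leq C$ gives \eqref{eq:vol}.

We use Berndtsson's division formula \cite{Ber}, in the formalism of \cite{And}. Fix $z\in S_t(c/4)$. Let $\nabla:=\delta-\bar\p$, where $\delta$ is contraction with $2\pi i\sum(\zeta_l-z_l)\p/\p\zeta_l$; it is an antiderivation of square zero. If $w=w_0+\cdots+w_n$ is a sum of smooth compactly supported $(l,l)$-forms $w_l$ in $\zeta$, and $\nabla w=0$, then $w_0(z)=\int w_n$ \cite{And}.

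Choose cutoff functions $\chi_l(\zeta_l)$ with gradients $O(t)$, whose product is $1$ on $S_t(c/2)$ and has compact support in $S_t(3c/4)$. The form
\[
\Theta:=\bigwedge_{l=1}^n\left(\chi_l-\frac{\bar\p\chi_l\wedge d\zeta_l}{2\pi i(\zeta_l-z_l)}\right)
\]
is $\nabla$-closed and holomorphic in $z$, with coefficients $O(t^{2n})$. Since $S_t(c)$ is convex, there are $(1,0)$-forms $h_i$, with bounded coefficients holomorphic in $(z,\zeta)$, such that $\delta h_i=\Psi_i(\zeta)-\Psi_i(z)$. Fix a smooth function $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $0<s\leq1$, put $\theta_i:=\chi(\|\Psi\|/s)\overline\Psi_i/\|\Psi\|^2$, as a function of $\zeta$, and
\begin{gather*}
\Xi:=1-\nabla\sum\theta_ih_i=\Xi'+\sum\Psi_i(z)\theta_i,\\
\Xi':=1-\chi(\|\Psi\|/s)+\sum\bar\p\theta_i\wedge h_i.
\end{gather*}
Taking $w=\De_t^mF_t\,\Theta\wedge\Xi^j$, we get $\De_t^mF_t=\sum g_i\Psi_i+r$ on $S_t(c/4)$, where
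\[
g_i(z):=\int\De_t^mF_t\,\theta_i\,\Theta\wedge\sum_{l=0}^{j-1}\Xi^l\wedge(\Xi')^{j-1-l},\qquad r(z):=\int\De_t^mF_t\,\Theta\wedge(\Xi')^j
\]
are holomorphic. Let $d:=\max\{\|\Psi(\zeta)\|,s\}$. Then $\theta_i=O(d^{-1})$, and $\Xi,\Xi'$ are $O(d^{-2})$. By \eqref{eq:vol} and a dyadic decomposition, $|g_i|\leq Ct^{4n}\sup|F_t|$, independently of $s$. Where $\|\Psi\|>2s$, we have $\sum\Psi_i\bar\p\theta_i=0$, so the $j$ forms $\bar\p\theta_i$ are linearly dependent and $(\Xi')^j=0$. By \eqref{eq:vol} again,
\[
|r|\leq Ct^{4n}\sup\{|F_t(\zeta)|:\ \zeta\in\overline{S_t(3c/4)},\ \|\Psi(\zeta)\|\leq2s\}.
\]
By compactness, this is negligible if we choose $s=s(t)$ small enough.
\end{proof}

\begin{lemma}\label{lem:rel}
Let $1\leq j\leq k$, and suppose that $\sum_{i\leq j}h_i\Phi_i=0$ in $\cA$. Then there is a skew-symmetric $j\times j$ matrix $(a_{il})$ over $\cA$ such that $\De^{mj}h_i=\sum_la_{il}\Phi_l$.
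\end{lemma}

\begin{proof}
The product $h_j\Phi_j$ is negligible on $V_{j-1,t}$. By Lemma \ref{lem:max}, so is $h_j$. If $j=1$, this means that $h_1=0$. If $j>1$, Lemma \ref{lem:div} gives $\De^mh_j=\sum_{i<j}c_i\Phi_i$. Apply induction to the relation $\sum_{i<j}(\De^mh_i+c_i\Phi_j)\Phi_i=0$, and put $a_{ji}=-a_{ij}:=\De^{m(j-1)}c_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
By Proposition \ref{prop:propag} and Lemma \ref{lem:div}, $\De^mf=\sum g_i\Phi_i$ with $g\in\cA^k$. Then $\sigma g-g$ is a relation among the $\Phi_i$. By Lemma \ref{lem:rel}, $\De^{mk}(\sigma g-g)=a\Phi$ with $a$ skew-symmetric. Write $a=\sigma b-b$ with $b$ skew-symmetric, and put $g':=\De^{mk}g-b\Phi$. Then $\sigma g'=g'$ and $\sum g_i'\Phi_i=\De^{m(k+1)}f$. Let $t\to\infty$ at the real points, and take real parts.
\end{proof}

\section{Noetherianity and coherence}\label{sec:noeth}

\begin{theorem}\label{thm:noeth}
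$R$ is Noetherian.
\end{theorem}

\begin{proof}
We show by induction on $d:=\dim\hR/I\hR$ that every proper ideal $I$ is finitely generated. If $d=0$, then $\fm^l\subset I+\fm^{l+1}$ for some $l$. Since $\fm^l$ is finitely generated, $\fm^l\subset I$ by Nakayama's lemma, and the assertion follows.

Let $d\geq1$, and suppose that $I$ is not finitely generated. Choose $P\supset I$ maximal among the ideals that are not finitely generated. As in Cohen's theorem \cite[Thm.\,3.4]{Mat}, $P$ is prime. By induction, $\dim\hR/P\hR=d$. The local ring $R/P$ is Noetherian, with completion $\hR/P\hR$. By flatness, every minimal prime of $P\hR$ contracts to $P$.

We use the Jacobian criterion for $\hR$ \cite[\S30]{Mat}: the gradients of the elements of a prime ideal $Q$ span a space of dimension $\operatorname{ht}Q$ over the residue field of $Q$.

\smallskip\noindent
\emph{Step 1. A reduced complete intersection.} This is an argument of Bertini type. Suppose that we have $\Phi_1,\ldots,\Phi_j\in P$ and constant vector fields $\xi_1,\ldots,\xi_j$ such that $\De_j:=\det(\xi_i\Phi_l)$ lies neither in $P$ nor in any minimal prime of $J_j:=(\Phi_1,\ldots,\Phi_j)\hR$. We start with $j=0$, $\De_0=1$. Let $\cS$ be the set of minimal primes of $J_j$; they have height $j$. For a constant vector field $\xi$, let $D_\xi u$ be the determinant obtained by applying $\xi_1,\ldots,\xi_j,\xi$ to $\Phi_1,\ldots,\Phi_j,u$. Then $D_\xi$ is a derivation that kills $\Phi_1,\ldots,\Phi_j$.

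Assume that $D_\xi a\notin P$, for some $\xi$ and some $a\in P$, and write $D=D_\xi$. We will construct $\Phi_{j+1}$, with $\xi_{j+1}=\xi$. Every minimal prime of $P\hR$ has height $\geq j+1$, so no member of $\cS$ contains $P$. By prime avoidance, after adding an element of $P^2$ to $a$, we can assume that $a$ lies in no member of $\cS$. Choose $b\in P^2$ outside the members of $\cS$, and outside those minimal primes of $J_j+(a)$ that do not contain $P$.

We can also assume that $E:=aDb-bDa$ lies in no member of $\cS$. Indeed, take a linear form $l$ with $\xi_il=0$ for $i\leq j$, and $\xi l=1$. Replacing $b$ by $(1+sl)b$ changes $E$ to $E+s(lE+ab\De_j)$. Since $ab\De_j$ lies in no member of $\cS$, all but finitely many $s\in\IR$ will do.

Put $\Phi_{j+1}:=a+\la b$, $\la\in\IR$. Then $\De_{j+1}=D\Phi_{j+1}\equiv Da \pmod P$, so $\De_{j+1}\notin P$. Suppose that a minimal prime $Q$ of $J_{j+1}$ contains $\De_{j+1}$. Then $Q$ contains $E$ and has height $\leq j+1$, so it is one of the finitely many minimal primes of $J_j+(E)$. If the same $Q$ occurred for two values of $\la$, it would be a minimal prime of $J_j+(a)$ containing $b$. It would then contain $P$, and be minimal over $P\hR$, contradicting $\De_{j+1}\notin P$. So all but finitely many $\la$ are suitable.

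The process stops at some $j=k\leq n$, with $D_\xi P\subset P$ for all $\xi$. In characteristic zero, a derivation that preserves an ideal preserves its minimal primes \cite{Sei}. So each minimal prime $Q$ of $P\hR$ is preserved by all $D_\xi$. Since $\De_k\notin Q$, the Jacobian criterion gives $\operatorname{ht}Q=k$. Hence $k=n-d<n$, and $k\geq1$ because $P\neq0$. After a linear change of coordinates, $\xi_i=\p/\p x_i$. Write $\Phi=(\Phi_1,\ldots,\Phi_k)$, $\De=\De_k$ and $J=J_k$.

If $\De$ is a unit, we can take the $\Phi_i$ as coordinates. Then $P\hR=J$, and $P=(\Phi)R$ by quasianalyticity and division by coordinates, a contradiction. So $J+(\De)$ is a proper ideal of height $k+1$. The complete intersection $J$ is unmixed and generically reduced, so it is the intersection of its minimal primes. These include the minimal primes of $P\hR$.

\smallskip\noindent
\emph{Step 2. There exists $g\in R\setminus P$ with $gP\subset J$.} Let $J'$ be the intersection of the minimal primes of $J$ that do not contain $P$. Then $J'P\subset J$. A prime containing both $P$ and $J'$ contains two distinct minimal primes of $J$, so $\hR/J$ is singular there, and the prime contains $\De$. Choose $p_1,\ldots,p_r\in P$ generating $P\hR$. Then, for some $e\geq1$ and $\hat a_i\in\hR$,
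\begin{equation}\label{eq:sep}
\De^e-\sum\hat a_ip_i\in J'.
\end{equation}

Let $I_1:=(\Phi,\De^{2e+1})R$. By induction, $R/I_1$ is Noetherian, so its completion $\hR/I_1\hR$ is faithfully flat over it. The linear system
\[
\Big(\De^e-\sum a_ip_i\Big)p_l=0,\qquad l=1,\ldots,r,
\]
has a solution in the completion, and therefore in $R/I_1$. We get $g_0=\De^e-\sum a_ip_i\in R$ with all $g_0p_l\in I_1$. Hence $g_0(\De^e-g_0)\equiv\De^{2e+1}u$ modulo $(\Phi)R$, for some $u\in R$. Let $v:=(1-4\De u)^{1/2}\in R$, $v(0)=1$, and put
\[
g:=2g_0-\De^e+v\De^e,\qquad g':=2g_0-\De^e-v\De^e.
\]
Then $gg'\in J$. Also $g\equiv(1+v)\De^e\pmod P$, so $g\notin P$.

Let $Q$ be a minimal prime of $J$ that does not contain $P$. By \eqref{eq:sep}, $g_0\De^e\in Q+(\De^{2e+1})$. Since $\De\notin Q$, we get $g_0\in Q+(\De^{e+1})$. So $g'$ is $\De^e$ times a unit modulo $Q$, and therefore $g\in Q$. Thus $g\in J'$, as required.

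\smallskip\noindent
\emph{Step 3.} Put $h:=\De^{m(k+1)}g\notin P$. By Theorem \ref{thm:ci}, $hP\subset(\Phi)R$. By maximality of $P$, we have $P+(h)=(q_1,\ldots,q_s,h)$ with $q_i\in P$. If $f\in P$, then $f=\sum c_iq_i+c_0h$, where $c_0\in P$ because $P$ is prime. Hence $P=(q_1,\ldots,q_s,\Phi)$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:oka}
The sheaf $\cQ$ is coherent.
\end{corollary}

\begin{proof}
The ring $R$ is regular, since its completion is. So any matrix over $R$ is the first differential $\varphi_1$ of a finite free resolution $(\varphi_i)$ of its cokernel. This defines a complex of free sheaves near $0$, and it suffices to show that the complex is acyclic at nearby points. By the Buchsbaum--Eisenbud criterion \cite[Thm.\,1.4.13]{BH}, acyclicity over a regular local ring means that, for each $i$, the ideal $I$ generated by the minors of $\varphi_i$ of the expected size has height $\geq i$ or is the unit ideal.

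This condition is open. If $I$ is proper at $0$, choose $n-i$ linear forms $l_j$ such that $I+(l_j)$ has finite colength $e$ at $0$. By semicontinuity of rank, $I+(l_j-l_j(a))+\fm_a^{e+1}$ has colength $\leq e$ at nearby points $a$, where $\fm_a$ is the maximal ideal at $a$. By Nakayama's lemma, $I+(l_j-l_j(a))$ has finite colength at $a$.
\end{proof}

\section{Patching local solutions}\label{sec:patch}

\begin{theorem}\label{thm:B}
If $\cF$ is a coherent sheaf of $\cQ$-modules on an open set $U\subset\IR^n$, then $H^1(U,\cF)=0$.
\end{theorem}

\subsection{Compact boxes}
We follow Cartan's method; cf.\ \cite[Ch.\,III]{GR}. Let a box be cut by a hyperplane $x_1=b$ into boxes $K'$ (on the left) and $K''$, with common face $K_0$.

\begin{lemma}\label{lem:cousin}
Let $E$ be an $r\times r$ matrix over $\cQ(K_0)$, of operator norm $<1/4$ on $K_0$. Then every row vector $u\in\cQ(K_0)^r$ can be written $u=u'+u''(I-E)$, with $u'\in\cQ(K')^r$ and $u''\in\cQ(K'')^r$.
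\end{lemma}

\begin{proof}
Take $u_t,E_t$ from Lemma \ref{lem:approx}, with $c$ so small that $\|E_t\|\leq1/4$ on $S_t(K_0,c)$. Let $0\leq\chi(\re z_1)\leq1$ be smooth, equal to $0$ for $\re z_1\leq b-c/2$ and to $1$ for $\re z_1\geq b+c/2$. If $v$ is a bounded holomorphic vector on $S_t(K_0,c)$, let $\phi$ be the Cauchy transform in $z_1$ of $v\,\p\chi/\p\bar z_1$. Then $v':=\chi v-\phi$ and $v'':=(1-\chi)v+\phi$ are holomorphic on $S_t(K',c)$ and $S_t(K'',c)$, respectively. The area of integration tends to $0$ as $t\to\infty$, so their supremum norms are $\leq2\|v\|$ for large $t$. The operator $v\mapsto v'+v''(I-E_t)=v-v''E_t$ therefore has an inverse of norm $\leq2$. So every $v$ can be written $w'+w''(I-E_t)$, with $w',w''$ holomorphic on these two domains and of norm $\leq4\|v\|$.

We use this to solve $u_t=u'_t+u''_t(I-E_t)$ successively. In passing from $t$ to $2t$, we have to decompose the error $u_{2t}-u_t+u''_t(E_{2t}-E_t)$. So $u'_{2t}-u'_t$ and $u''_{2t}-u''_t$ are bounded by $\varepsilon(t)(1+\|u''_t\|)$, with $\varepsilon(t)$ negligible. Hence $\|u_t''\|$ is bounded and the increments are negligible. Apply Lemma \ref{lem:sum} and take real parts.
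\end{proof}

\begin{lemma}\label{lem:box}
A coherent sheaf $\cF$ near a compact box $K$ is generated along $K$ by finitely many sections, and $H^1(K,\cF)=0$.
\end{lemma}

\begin{proof}
We use induction on $\dim K$; the case of a point is trivial. Fix a class in $H^1(K,\cF)$. By the inductive hypothesis for the slices of $K$, and compactness, we can cut $K$ into parallel slabs on each of which $\cF$ is generated by finitely many sections and the class vanishes. It suffices to show that these two properties pass from adjacent boxes $K',K''$ to their union.

We first show that every section of $\cF$ over $K_0$ is the sum of sections over $K'$ and $K''$. Let $s',s''$ be columns of generators over $K',K''$. By the inductive hypothesis for the sheaves of relations on $K_0$, every section over $K_0$ has the form $us'$, and $s'=As''$, $s''=Bs'$, where $u,A,B$ have entries in $\cQ(K_0)$. Choose a polynomial matrix $A'$ such that $E:=(A-A')B$ has norm $<1/4$ on $K_0$. Then $(I-E)s'=A's''$. By Lemma \ref{lem:cousin}, $us'=u's'+u''A's''$, as required.

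The Mayer--Vietoris sequence now shows that the class vanishes on $K'\cup K''$. Next, let $a\in K'\cup K''$. Represent an element of $\cF_a/\fm_a\cF_a$ by sections over $K'$ and $K''$ (taking $0$ on a box that does not contain $a$). Their difference is a section over $K_0$ of the coherent subsheaf $\sum(x_i-a_i)\cF$, to which the preceding paragraph also applies. So the element is represented by a section over $K'\cup K''$. We conclude by Nakayama's lemma and compactness.
\end{proof}

\subsection{Exhaustion}
For a box $K$, the space $\cQ(K)$ is a (DFS)-space, i.e., a countable inductive limit of Banach spaces with compact inclusions. A set is bounded if its elements satisfy \eqref{eq:DC} on a common neighbourhood of $K$, with common constants. Let $n\geq2$ and $K_j:=[-j,j]^n$.

\begin{lemma}\label{lem:decomp}
For each $j$, there is a bounded set $B\subset\cQ(K_j)$ with the following property. Given $l>j$ and a bounded set $B'\subset\cQ(K_{j+1})$, there is a bounded set $B''\subset\cQ(K_l)$ such that $B'\subset B''+B$ on $K_j$.
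\end{lemma}

\begin{proof}
By Lemma \ref{lem:approx}, each $u\in B'$ is a sum $\sum v_t$, with $|v_t|\leq Ce^{-\om(ct)}$ on $S_t(K_{j+1},c)$, where $C,c$ depend only on $B'$. Let $L$ be the Laplacian. By Cauchy's estimates, $\sum_i(-s^2)^iL^iv_t(x)/(2i)!$ is a harmonic function of $(x,s)$ near $K_{j+1}\times[-c'/t,c'/t]$, for a small constant $c'$. It equals $v_t$ when $s=0$, and it is $O(t\sup|v_t|)$ together with its gradient. Represent it by Green's formula on this box, and put $s=0$.

The Newtonian kernel continues holomorphically as long as the real part of the squared distance is positive. So the two faces $s=\pm c'/t$ contribute a function $v'_t$ holomorphic on $S_t(K_l,c'')$, for some $c''>0$. The other faces contribute a function $v_t''$ holomorphic on
\[
\Omega:=\{x+iy:\ \dist(x,K_j)<1/4,\ |y|<1/(2n)\}.
\]
Both are $O(t^A\sup|v_t|)$ for some $A$. By Lemma \ref{lem:sum}, the sums $\sum v'_t$ have real parts in a bounded subset of $\cQ(K_l)$. The sums $\sum v_t''$ are uniformly bounded on the convex set $\Omega$. On a fixed neighbourhood $\Omega'\Subset\Omega$ of $K_j$, each of them is therefore within $1$ of one of finitely many polynomials. Let $B$ consist of the real parts on $\IR^n$ of the holomorphic functions bounded by $1$ on $\Omega'$.
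\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The graph of a proper real-analytic function on $U$ is a closed submanifold of $\IR^{n+1}$, and the direct image of $\cF$ is coherent. So we can assume that $U=\IR^n$, $n\geq2$. By Lemma \ref{lem:box}, it suffices to show that $\varprojlim^1X_j=0$, where $X_j:=\cF(K_j)$.

A choice of generators presents $X_j$ as a quotient of $\cQ(K_j)^r$, by Lemma \ref{lem:box}. The kernel is closed, because membership in a submodule of a stalk is determined by jets (Krull's theorem). So $X_j$ is a (DFS)-space, its bounded sets lift to bounded sets, and its topology does not depend on the generators.

We use the following criterion \cite{BV}, \cite[\S3.2]{Wen}. A projective sequence of (DFS)-spaces has $\varprojlim^1X_j=0$ if, for all $l>j$, there is a bounded $B\subset X_j$ such that every bounded $B'\subset X_{j+1}$ satisfies $B'\subset B''+B$ in $X_j$, for some bounded $B''\subset X_l$. To verify the hypothesis, choose generators of $\cF$ over $K_l$, express the elements of $B'$ in terms of them, and apply Lemma \ref{lem:decomp} to the coefficients.
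\end{proof}

\section{Proof of the division theorem}\label{sec:proof}
We no longer assume \eqref{eq:G}.

\subsection{Necessity of the growth condition}\label{subsec:nec}
Divisors of the following kind occur in \cite{Th} and in the examples of \cite{BK}. Here $M$ is arbitrary, subject to \S\ref{subsec:DC}, and $t$ is a real variable.

\begin{proposition}\label{prop:nec}
Let $k\geq2$ and $\varphi:=x^2+y^{2k}$. Suppose that every $f\in\cQ((-1,1)^2)$ which is formally divisible by $\varphi$ at $0$ has its germ in $\varphi R_2$. Then the inequality in \eqref{eq:G} holds for every $\beta<1-1/k$.
\end{proposition}

\begin{proof}
Let $E$ be the Banach space of $f\in\cC^\infty([-1,1]^2)$ that are formally divisible by $\varphi$ at $0$ and satisfy $\|f\|:=\sup|\p^\al f|/(\al!\,M_{|\al|})<\infty$. For $l\geq2$, put
\[
\Lambda_{y,l}(f):=\sum_{j<l}\frac{\p_x^jf(0,y)}{j!}(iy^k)^j.
\]
If $f=\varphi g$ and $g_j:=\p_x^jg(0,y)/j!$, the sum telescopes to $-g_{l-2}(iy^k)^l-g_{l-1}(iy^k)^{l+1}$. So each $f\in E$ satisfies $|\Lambda_{y,l}(f)|\leq(my^k)^lM_l$ for all $l\geq2$ and $0<y\leq1/m$, for some integer $m$. By Baire's theorem, there is a single $m$ such that
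\begin{equation}\label{eq:baire}
|\Lambda_{y,l}(f)|\leq\|f\|(my^k)^lM_l,\qquad f\in E,\quad l\geq2,\quad0<y\leq1/m.
\end{equation}

For large $t$, put $l:=N(t)$, $y_0:=(e^2mt)^{-1/k}$, $s:=2^{k+1}e^2mt$, $\la:=s^2\om(s)$, and
\[
u(y):=\exp\big(-\om(t)-le^{t(y_0-y)}\big),\qquad f:=u\cdot(1-e^{-\la\varphi})\in E.
\]
We claim that $6\om(s)>le^{ty_0/2}$. Suppose not. For $|\im y|\leq1/t$, we have $\re e^{t(y_0-y)}\geq\frac12e^{t(y_0-\re y)}$. So $|u|\leq e^{-\om(t)}$, and $\|u\|\leq1$ by Cauchy's estimates. Now let $|\im x|,|\im y|\leq1/s$.
\begin{itemize}
\item If $\re y\geq y_0/2$, then $\arg y$ is small, and $\re y^{2k}\geq\frac12(y_0/2)^{2k}=2s^{-2}$. Hence $\re\varphi\geq s^{-2}$.
\item If $\re y<y_0/2$, then $|u|\leq\exp(-\frac12le^{ty_0/2})\leq e^{-3\om(s)}$, while $\re\varphi\geq-s^{-2}-Cs^{-2k}\geq-2s^{-2}$.
\end{itemize}
In both cases, $|ue^{-\la\varphi}|\leq e^{-\om(s)}$. Therefore $\|f\|\leq2$, and \eqref{eq:baire} gives $|\Lambda_{y_0,l}(f)|\leq2e^{-\om(t)-2l}$.

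On the other hand, $b:=\la y_0^{2k}=4^{k+1}\om(s)\geq l$, by \eqref{eq:om}. By Chebyshev's inequality for the Poisson distribution with mean $b$,
\[
\Lambda_{y_0,l}(f)=u(y_0)\Big(1-e^{-b}\sum_{2j<l}\frac{b^j}{j!}\Big)\geq e^{-\om(t)-l}\Big(1-\frac4b\Big).
\]
This is a contradiction for large $t$, and proves the claim. Since $l\geq\om(t)/\log t$, and $ty_0$ is a constant times $t^{1-1/k}$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}
Theorem \ref{thm:noeth} is the implication (1)$\Rightarrow$(4), and (4)$\Rightarrow$(5) is trivial. If $R_n$ is Noetherian, its completion is faithfully flat over it, so (4)$\Rightarrow$(3). Under (5), the quotient $R_2$ of $R_n$ is Noetherian, so the hypothesis of Proposition \ref{prop:nec} holds for every $k$. It also holds under (3), and under (2), because $x^2+y^{2k}$ vanishes only at $0$. Thus each of (2), (3), (5) implies (1).

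Finally, assume (1), and consider the data of (2). By (3), there are local solutions of class $\cQ$. Their differences form a cocycle with values in the sheaf of relations among the $\Phi_j$, which is coherent by Corollary \ref{cor:oka}. By Theorem \ref{thm:B}, the local solutions can be corrected so as to agree on overlaps. This proves (2).

The assertions on sheaves in Corollary \ref{cor:main} have already been proved. The regular local ring $R_n$ is Henselian by the implicit function theorem. It has dimension $n$, contains its residue field $\IR$, and is preserved by the derivations $\p/\p x_i$, so it is excellent \cite[Thm.\,102]{MatCA}. An excellent Henselian local ring has the approximation property, by Popescu's theorem \cite{Pop}.\qed

\begin{thebibliography}{99}
\bibitem{And} M. Andersson, \emph{Integral representation with weights I}, Math. Ann. \textbf{326} (2003), 1--18.
\bibitem{BBB} A. Belotto da Silva, I. Biborski and E. Bierstone, \emph{Solutions of quasianalytic equations}, Selecta Math. (N.S.) \textbf{23} (2017), 2523--2552.
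\bibitem{BK} A. Belotto da Silva and A. Kiro, \emph{Division and noetherianity in quasianalytic Denjoy--Carleman classes}, arXiv:2610.40265.
\bibitem{Ber} B. Berndtsson, \emph{A formula for interpolation and division in $\IC^n$}, Math. Ann. \textbf{263} (1983), 399--418.
\bibitem{Bib} I. Biborski, \emph{On the geometric and differential properties of closed sets definable in quasianalytic structures}, arXiv:1511.05071.
\bibitem{BM04} E. Bierstone and P.D. Milman, \emph{Resolution of singularities in Denjoy--Carleman classes}, Selecta Math. (N.S.) \textbf{10} (2004), 1--28.
\bibitem{BM17} E. Bierstone and P.D. Milman, \emph{Malgrange division by quasianalytic functions}, J. London Math. Soc. (2) \textbf{95} (2017); arXiv:1606.07824.
\bibitem{BV} R.W. Braun and D. Vogt, \emph{A sufficient condition for $\operatorname{Proj}^1\mathcal X=0$}, Michigan Math. J. \textbf{44} (1997), 149--156.
\bibitem{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, revised ed., Cambridge Univ. Press, 1998.
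\bibitem{Ch} C.L. Childress, \emph{Weierstrass division in quasianalytic local rings}, Canad. J. Math. \textbf{28} (1976), 938--953.
\bibitem{Cos} M. Coste, \emph{An introduction to o-minimal geometry}, Ist. Editoriali e Poligrafici Internazionali, Pisa, 2000.
\bibitem{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996), 497--540.
\bibitem{Dyn} E.M. Dyn'kin, \emph{Pseudoanalytic extension of smooth functions. The uniform scale}, Amer. Math. Soc. Transl. (2) \textbf{115} (1980), 33--58.
\bibitem{GR} H. Grauert and R. Remmert, \emph{Theory of Stein spaces}, Springer, 1979.
\bibitem{Hor} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.
\bibitem{MatCA} H. Matsumura, \emph{Commutative algebra}, 2nd ed., Benjamin/Cummings, 1980.
\bibitem{Mat} H. Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.
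\bibitem{Now} K.J. Nowak, \emph{On division of quasianalytic function germs}, Internat. J. Math. \textbf{24} (2013).
\bibitem{PW} J. Pila and A.J. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. \textbf{133} (2006), 591--616.
\bibitem{Pop} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986), 85--115.
\bibitem{RSW} J.-P. Rolin, P. Speissegger and A.J. Wilkie, \emph{Quasianalytic Denjoy--Carleman classes and o-minimality}, J. Amer. Math. Soc. \textbf{16} (2003), 751--777.
\bibitem{Sei} A. Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. \textbf{89} (1967), 22--42.
\bibitem{Th} V. Thilliez, \emph{On quasianalytic local rings}, Expo. Math. \textbf{26} (2008), 1--23.
\bibitem{Wen} J. Wengenroth, \emph{Derived functors in functional analysis}, Lecture Notes in Math. \textbf{1810}, Springer, 2003.
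\end{thebibliography}
\end{document}
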